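\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1.18in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\loc}{\mathrm{loc}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

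\title[Partial regularity of viscosity solutions]{Partial regularity of viscosity solutions to the special Lagrangian equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every continuous viscosity solution of the special Lagrangian equation in dimension three is real analytic outside a relatively closed set of measure zero. The phase is arbitrary, and we assume neither convexity nor any bound on derivatives. The Hessian of the solution is a Radon measure, which by an example of Mooney and Savin need not be a function, and the regular part of the gradient graph has locally finite volume. Partial regularity also holds for H\"older continuous subcritical phases, where we show that the singular set can have dimension arbitrarily close to three. It holds as well for the almost calibrated graphical Lagrangian mean curvature flow in $\C^3$, and for the phase-zero equation in dimension four. The proofs rest on a borderline Cordes estimate for viscosity inequalities, valid in every dimension.
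\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gradient graph in $\C^n$ is special Lagrangian, and hence volume-minimizing, when its potential solves a fully nonlinear equation found by Harvey--Lawson \cite{HL82}. The same authors later solved the Dirichlet problem for this equation, for every phase and all continuous boundary data on a ball \cite{HL09}. Their solutions are viscosity solutions, and a priori they are only continuous. To obtain a submanifold from this existence theorem one needs a regularity theorem.

For large phases the solutions are analytic. For the remaining, subcritical, phases there are singular solutions already in dimension three \cite{NV10,WY13,MS24}, and the known positive results assume some control of the Hessian. A recent one is due to Bhattacharya--Orriols--Skorobogatova \cite{BOS26}. They show that Hamiltonian stationary potentials with bounded Hessian and Lagrangian angle in $W^{1,2}$ are smooth outside a set of codimension five, and that this is sharp even for special Lagrangian graphs. In dimensions three and four, therefore, a viscosity solution is singular exactly where its Hessian is locally unbounded. The equation loses its ellipticity at such points, and the question left is how many of them there can be.

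We show here that in dimension three they form a null set.

\subsection{Main results}
Let $\Ucal\subset\R^n$ be open. The special Lagrangian equation is
\begin{equation}\label{eq:SL}
  F_n(D^2u)=\theta,
  \qquad
  F_n(A):=\sum_{j=1}^n\arctan\lambda_j(A),
\end{equation}
where $\lambda_j(A)$ are the eigenvalues of the symmetric matrix $A$, and the phase $\theta\in(-n\pi/2,n\pi/2)$ is a constant. The phase is called subcritical if $|\theta|<(n-2)\pi/2$. When $\theta$ is a function, \eqref{eq:SL} is known as the Lagrangian mean curvature equation. For a continuous function $u$ we let $\Sigma_u$ be the set of points that have no neighborhood in which $u$ is of class $C^2$. This set is relatively closed.

\begin{question}\label{q:main}
If $u$ is a continuous viscosity solution of \eqref{eq:SL}, does $\Sigma_u$ have measure zero?
\end{question}

To our knowledge this has been open for every subcritical phase, and it was not known that such a solution has a single regular point. Our main theorem answers the question in dimension three, and for phase zero in dimension four.

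\begin{theorem}\label{thm:main}
Let $u\in C(\Ucal)$ be a viscosity solution of \eqref{eq:SL} with constant phase. Suppose that $n=3$, or that $n=4$ and $\theta=0$. Then
\[
  u\text{ is real analytic in }\Ucal\setminus\Sigma_u
  \qquad\text{and}\qquad
  |\Sigma_u|=0.
\]
Moreover, $Du\in BV_\loc(\Ucal)$. When $n=3$, the graph of $Du$ over $K\setminus\Sigma_u$ has finite volume for every compact set $K\subset\Ucal$.
\end{theorem}

The space $BV$ cannot be replaced by $W^{1,1}$ when $n=3$, because the gradient of the solution of Mooney--Savin \cite{MS24} jumps across a surface.

The proof allows the phase to vary. In that generality the conclusion on the size of the singular set is essentially the best possible.

\begin{theorem}\label{thm:variable}
Let $n=3$ and $\alpha\in(0,1)$, and let $\theta\in C^{0,\alpha}_\loc(\Ucal)$ take values in $(-\pi/2,\pi/2)$. If $u\in C(\Ucal)$ is a viscosity solution of \eqref{eq:SL}, then
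\[
  u\in C^{2,\alpha}_\loc(\Ucal\setminus\Sigma_u),
  \qquad |\Sigma_u|=0,
  \qquad Du\in BV_\loc(\Ucal),
\]
and the graph of $Du$ over $K\setminus\Sigma_u$ has finite volume for every compact set $K\subset\Ucal$.

On the other hand, for every $s\in(2,3-\alpha)$ there are such $\theta$ and $u$ for which $\Sigma_u$ has Hausdorff dimension $s$.
\end{theorem}

Behind the three-dimensional statements is an estimate which uses no equation. It only requires the graph to be almost calibrated in the viscosity sense.

\begin{theorem}\label{thm:BV}
Let $n=3$ and $0<\kappa\le\pi/2$. Suppose that $u\in C(\Ucal)$ satisfies
\begin{equation}\label{eq:almost-calibrated}
  -\frac\pi2+\kappa\le F_3(D^2u)\le\frac\pi2-\kappa
\end{equation}
in the viscosity sense. Then $u$ is locally Lipschitz, $D^2u$ is a Radon measure, and
\begin{equation}\label{eq:BV-estimate}
  |D^2u|(B_r(x))\le\frac C\kappa\left(r^3+\frac1{r^2}\int_{B_{2r}(x)}|Du|^2\right)
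\end{equation}
whenever $B_{2r}(x)\Subset\Ucal$, where $C$ is an absolute constant.
\end{theorem}

The margin $\kappa$ is necessary: for $\kappa=0$, every continuous function of one variable satisfies \eqref{eq:almost-calibrated}. Since no continuity of the angle is required, Theorem \ref{thm:BV} also applies to the time slices of the graphical Lagrangian mean curvature flow.

\begin{theorem}\label{thm:flow}
Let $n=3$, let $I$ be an open interval, and let $u\in C(\Ucal\times I)$ be a viscosity solution of $\partial_tu=F_3(D^2u)$. Suppose that for some $\kappa\in(0,\pi/2]$,
\begin{equation}\label{eq:time-Lipschitz}
  |u(x,t)-u(x,s)|\le\Bigl(\frac\pi2-\kappa\Bigr)|t-s|
  \qquad\text{for all }x\in\Ucal\text{ and }s,t\in I.
\end{equation}
Then $u$ is smooth outside a relatively closed subset of $\Ucal\times I$ of measure zero.
\end{theorem}

Condition \eqref{eq:time-Lipschitz} says that the flow is almost calibrated. By the comparison principle of Chen--Pang \cite{CP09}, it holds for the entire solution whose initial datum is any $C^2$ function satisfying \eqref{eq:almost-calibrated}.

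\medskip

For uniformly elliptic equations, partial regularity combines two ingredients. Solutions are twice differentiable almost everywhere, by estimates going back to Lin \cite{Lin86}, and they are smooth near such points, by Savin's small perturbation theorem \cite{Sav07}. Armstrong--Silvestre--Smart \cite{ASS12} refined this argument to a bound on the dimension of the singular set. Savin's theorem applies to \eqref{eq:SL}. The first ingredient does not, because a lower bound on a matrix of given subcritical phase implies no upper bound. The points at which paraboloids touch a solution may thus concentrate on a null set. For the $\sigma_2$ equation, Shankar--Yuan \cite{SY25} also pair Savin's theorem with almost everywhere twice differentiability; see also Chaudhuri--Trudinger \cite{CT05}. There the Hessian is confined to a convex cone, which makes it a measure from the start. No such cone is available at subcritical phases.

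In dimension three, viscosity solutions of \eqref{eq:SL} with $|\theta|\ge\pi/2$ are analytic by the estimates of Warren--Yuan \cite{WaY09,WaY10}. Convex solutions are analytic in every dimension, by Chen--Shankar--Yuan \cite{CSY23}, and Yuan \cite{Yua01} obtained $C^{2,\alpha}$ estimates in dimension three under a Hessian bound. The singular solutions of Nadirashvili--Vl\u{a}du\c{t} \cite{NV10} and Wang--Yuan \cite{WY13} have an isolated singularity and a smooth gradient graph. The solution of Mooney--Savin \cite{MS24} has a two-dimensional singular set, and its gradient graph is not minimal. So the regularity theory of minimal surfaces, which is the main tool in \cite{BOS26}, does not apply to general viscosity solutions. Fan \cite{Fan26b} has shown that the gradient graph is smooth and minimizing for three-dimensional solutions that are both semiconvex and in $W^{2,1}$. Fan--Li--Wang \cite{FLW26} showed that interior H\"older and gradient estimates in terms of the oscillation fail at subcritical phases, while Li--Wei \cite{LW26} obtained estimates for three-dimensional solutions of small height.

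\subsection{Overview of the proofs}

\subsubsection{The Hessian measure}
In dimension three, the volume element of a smooth gradient graph of angle $\theta$ satisfies $\cos\theta\,\sqrt{\det g}=1-\sigma_2(D^2u)$, and $\sigma_2(D^2u)$ is a divergence. For smooth solutions this familiar identity bounds the Hessian in $L^1$. The difficulty is that a viscosity solution cannot be integrated by parts, and that no approximation by smooth solutions is at hand.

We keep only one consequence of the equation, the inequality
\begin{equation}\label{eq:intro-Cordes}
  |\Delta u|\le\sqrt{|D^2u|^2+M^2}-\delta .
\end{equation}
It is a limiting case of the condition $|\Delta u|\le k|D^2u|+M$, $k<1$, of Cordes \cite{Cor56}, under which one has $W^{2,2}$ estimates. The constant $\delta>0$ is what is left of the ellipticity along matrices that are large and nearly of rank one.

The point of \eqref{eq:intro-Cordes} is that it survives regularization. We solve a penalized equation in which the right-hand side of \eqref{eq:intro-Cordes} is truncated at a large height. The truncation restores a strict Cordes condition and bounds the Laplacian, so the solution lies in $W^{2,p}$ for all finite $p$. It is also invisible in the comparison with $u$, where only matrices of controlled size occur. We can then integrate by parts on the approximations and pass to the limit. The contraction argument used to solve the penalized equation is that of Talenti and Campanato \cite{Tal65,Cam89}. The idea of modifying an equation at large Hessians in order to obtain strong solutions appears in the work of Krylov \cite{Kry12}. As an auxiliary step we need $u$ to be locally Lipschitz, which we check by the method of Ishii--Lions \cite{IL90}.

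\subsubsection{The singular set}
Once $D^2u$ is a measure, at almost every point the rescalings of $u$ are close to a quadratic polynomial in $L^1$. The $\eps$-regularity theorem requires closeness in $L^\infty$, and the usual local maximum principle needs uniform ellipticity. We use instead that $W^{2,1}$ embeds in $L^\infty$ in two variables. This gives uniform closeness on the two-dimensional skeleton of a fine grid, and comparison with paraboloids extends it to the faces of higher dimension. As in \cite{BOS26}, the theorems of Savin \cite{Sav07} and Fan \cite{Fan26a} then give regularity.

\begin{remark}\label{rem:limits}
We do not obtain a bound on the Hausdorff dimension of $\Sigma_u$ for constant phases. Question \ref{q:main} also remains open for the subcritical phases not covered by Theorem \ref{thm:main}, and \eqref{eq:intro-Cordes} fails for all of them. Indeed, by symmetry we may take $\theta\ge0$, and then $|\theta-\pi|<(n-2)\pi/2$ in each remaining case. So there are matrices of phase $\theta$ for which two equal eigenvalues tend to $+\infty$ while the others stay bounded.
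\end{remark}

\subsection*{Organization}
Section \ref{sec:notation} fixes notation. Section \ref{sec:algebra} contains two matrix inequalities for $F_n$, and Section \ref{sec:Lipschitz} the Lipschitz bound. In Section \ref{sec:measure} we prove the borderline Cordes estimate and deduce Theorem \ref{thm:BV}. The regularity statements of Theorems \ref{thm:main}, \ref{thm:variable} and \ref{thm:flow} are proved in Section \ref{sec:eps-reg}, and the examples are given in Section \ref{sec:examples}.

\section{Notation and conventions}\label{sec:notation}

We denote by $B_r(x)$ the open ball of radius $r$, and by $Q_r(x)$ the open coordinate cube of side $2r$, centered at $x$. The center is omitted when it is the origin. The Lebesgue measure of a set $E$ is $|E|$. If the distributional Hessian of $u$ is a measure, its total variation is $|D^2u|$.

The eigenvalues of $A\in\Sym(n)$ are ordered as $\lambda_1\ge\dots\ge\lambda_n$. We write $|A|$ for the Hilbert--Schmidt norm, $\|A\|$ for the operator norm, and $A[\xi]=A\xi\cdot\xi$. We set $\sigma_2(A)=\frac12\bigl((\tr A)^2-|A|^2\bigr)$. The function $F_n$ is odd and nondecreasing, and it satisfies
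\begin{equation}\label{eq:F-basic}
  F_n(A+t\,\Id)\le F_n(A)+nt\quad(t\ge0),
  \qquad
  \det(\Id+iA)=e^{iF_n(A)}\sqrt{\det(\Id+A^2)}.
\end{equation}
For $n=3$, taking real parts gives
\begin{equation}\label{eq:cosine}
  1-\sigma_2(A)=\cos F_3(A)\,\sqrt{\det(\Id+A^2)}.
\end{equation}

A matrix is an \emph{upper test matrix} for a continuous function $u$ at $x$ if it is the Hessian at $x$ of a $C^2$ function touching $u$ from above at $x$. \emph{Lower test matrices} are defined with functions touching from below. The statement $a\le F_n(D^2u)\le b$ in the viscosity sense means that $F_n\ge a$ on upper test matrices and $F_n\le b$ on lower test matrices.

We use the theorem on sums \cite[Theorem 3.2]{CIL92} in the following form. Let $v,w$ be continuous, and suppose that $v(x)-w(y)-\psi(x-y)$ has a local maximum at $(x_0,y_0)$, where $\psi$ is $C^2$ near $x_0-y_0$. Put $Z=D^2\psi(x_0-y_0)$. Then for every $\tau>0$ there are $X,Y\in\Sym(n)$ with
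\begin{equation}\label{eq:sums}
  X[\xi]-Y[\zeta]\le(Z+\tau Z^2)[\xi-\zeta]
  \qquad\text{for all }\xi,\zeta\in\R^n.
\end{equation}
Here $X$ is a limit of upper test matrices for $v$ at points tending to $x_0$, and $Y$ is a limit of lower test matrices for $w$ at points tending to $y_0$. When $\psi(h)=\frac\Lambda2|h|^2$, there are such limits $X,Y$ satisfying
\begin{equation}\label{eq:sums-quadratic}
  -3\Lambda\,\Id\le X\le Y\le3\Lambda\,\Id.
\end{equation}

\section{Two inequalities for the special Lagrangian operator}\label{sec:algebra}

\subsection{A borderline Cordes inequality}
The first lemma is the source of the restriction on the dimension.

\begin{lemma}\label{lem:Cordes}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $A\in\Sym(3)$ and $F_3(A)\le\pi/2-\kappa$ with $\kappa>0$, then
\[
  \tr A\le\sqrt{|A|^2+2}-\frac\kappa3 .
\]
\item If $A\in\Sym(4)$ and $F_4(A)\le0$, then
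\[
  \tr A\le\sqrt{|A|^2+25}-\frac25 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B=A+\frac\kappa3\Id$, so that $F_3(B)\le\pi/2$. Choose $t\ge0$ with $F_3(B+t\,\Id)=\pi/2$. By \eqref{eq:cosine},
\[
  1=\sigma_2(B+t\,\Id)=\sigma_2(B)+2t\tr B+3t^2.
\]
Hence $\tr B\le0$ or $\sigma_2(B)\le1$. In both cases $\tr B\le\sqrt{|B|^2+2}$. Since $|B-A|=\kappa/\sqrt3$, we obtain
\[
  \tr A+\kappa\le\sqrt{|A|^2+2}+\frac\kappa{\sqrt3}.
\]
The claim follows because $1-1/\sqrt3>1/3$.

(ii) If $\lambda_1\le1$, then $\tr A\le4$ and the inequality holds. So let $\theta_j=\arctan\lambda_j$, and assume that $\theta_1>\pi/4$. There are three cases.

If $\lambda_3>0$, then $\theta_1+\theta_2+\theta_3\le-\theta_4<\pi/2$. The tangent is superadditive on $[0,\pi/2)$, so $\lambda_1+\lambda_2+\lambda_3\le-\lambda_4$. Thus $\tr A\le0$.

If $\lambda_2\le0$, then $\lambda_2+\lambda_3+\lambda_4\le\theta_2+\theta_3+\theta_4\le-\theta_1$. Thus $\tr A\le\lambda_1-\pi/4$.

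If $\lambda_2>0\ge\lambda_3$, then $|\theta_3|+|\theta_4|\ge\theta_1+\theta_2$. The number $(\theta_1+\theta_2)/2$ is at least $\theta_2$ and at least $\pi/8$. By convexity of the tangent,
\[
  |\lambda_3|+|\lambda_4|\ge2\tan\frac{\theta_1+\theta_2}2\ge\lambda_2+\tan\frac\pi8 .
\]
Thus $\tr A\le\lambda_1-\tan(\pi/8)$.

Since $\lambda_1\le|A|$ and $\pi/4>\tan(\pi/8)>2/5$, the inequality holds in each case.
\end{proof}

\subsection{A gain of \texorpdfstring{$\pi$}{pi} in the doubling of variables}
In the method of Ishii--Lions, a negative direction of the doubling function is usually converted into a contradiction by uniform ellipticity. For $F_n$ the next lemma serves this purpose.

\begin{lemma}\label{lem:gain}
Let $Z\in\Sym(n)$ be invertible with exactly one negative eigenvalue, and suppose that $\|Z^{-1}\|\le\sin(\gamma/n)$ for some $\gamma\in(0,\pi/2)$. If $X,Y\in\Sym(n)$ satisfy
\[
  X[\xi]-Y[\zeta]\le Z[\xi-\zeta]
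  \qquad\text{for all }\xi,\zeta\in\R^n,
\]
then $F_n(Y)-F_n(X)\ge\pi-\gamma$.
\end{lemma}

\begin{proof}
Taking $\zeta=0$ gives $X\le Z$. After replacing $X$ by $X-\tau\,\Id$ and letting $\tau\downarrow0$ at the end, we may assume that $X<Z$. Maximizing in $\xi$ then yields
\[
  Y\ge T(X):=Z(Z-X)^{-1}Z-Z=X(\Id-Z^{-1}X)^{-1}.
\]
It is enough to bound from below the continuous function $G(X):=F_n(T(X))-F_n(X)$ on the convex set $\{X<Z\}$.

Put $E=Z^{-1}X(\Id+iX)^{-1}$. Then
\[
  (\Id+iT(X))(\Id-Z^{-1}X)=\Id+iX-Z^{-1}X=(\Id-E)(\Id+iX).
\]
The determinant of $\Id-Z^{-1}X$ is real and nonzero. By \eqref{eq:F-basic}, it follows that $G(X)$ is congruent modulo $\pi$ to the argument of $\det(\Id-E)$. Since $\|E\|\le\|Z^{-1}\|$, every eigenvalue of $\Id-E$ has argument in $[-\gamma/n,\gamma/n]$. Therefore $G$ takes values in $\pi\Z+[-\gamma,\gamma]$. By connectedness, it takes values in just one of these disjoint intervals.

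To identify the interval, let $X=-t\,\Id$ with $t\to\infty$. Then $T(X)\to-Z$, and
\[
  G(X)\longrightarrow\frac{n\pi}2-F_n(Z).
\]
The limit is within $n\arctan\|Z^{-1}\|\le\gamma$ of $\pi$, because $Z$ has exactly one negative eigenvalue. Hence $G\ge\pi-\gamma$.
\end{proof}

\section{Lipschitz continuity}\label{sec:Lipschitz}

The bound below depends on the modulus of continuity of $u$. By \cite{FLW26}, it cannot depend only on the oscillation.

\begin{lemma}\label{lem:Lipschitz}
Let $0<\kappa\le\pi/2$. Suppose that $u\in C(\Ucal)$ satisfies $a\le F_n(D^2u)\le b$ in the viscosity sense, where $a,b$ are constants with $b-a\le\pi-2\kappa$. If $B_{2R}(x_*)\Subset\Ucal$ and $R\le1/2$, then $u$ is Lipschitz in $B_R(x_*)$. Its Lipschitz constant is bounded in terms of $n$, $\kappa$, $R$ and the modulus of continuity $\omega$ of $u$ on $\overline B_{2R}(x_*)$.
\end{lemma}

\begin{proof}
Let $\phi(s)=s-s^2/4$. On $[0,1]$ we have $\phi(s)\ge s/2$, $\phi'\ge1/2$ and $\phi''=-1/2$. Fix $z\in B_R(x_*)$, put $\nu=\kappa/(2n)$, and consider
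\[
  \Psi(x,y)=u(x)-\nu|x-z|^2-u(y)-L\phi(|x-y|),
  \qquad x,y\in\overline B_R(z).
\]
We claim that $\Psi\le0$ if $L$ is large in terms of the stated quantities. Taking $x=z$ then gives $u(z)-u(y)\le L|z-y|$ for $|z-y|\le R$, which proves the lemma.

Suppose that $\Psi$ has a positive maximum at $(x_0,y_0)$. Then $x_0\ne y_0$, and
\[
  |x_0-y_0|\le\frac{2\omega(1)}L,
  \qquad
  \nu|x_0-z|^2\le\omega(|x_0-y_0|).
\]
So both points are interior when $L$ is large. The Hessian $Z$ of $h\mapsto L\phi(|h|)$ at $x_0-y_0$ has the simple eigenvalue $-L/2$, and its other eigenvalues are at least $L/2$. Choose $\tau>0$ so small that $Z+\tau Z^2$ is invertible, has exactly one negative eigenvalue, and has inverse of norm at most $3/L$.

The theorem on sums, applied to $u-\nu|\cdot-z|^2$ and $u$, gives matrices $X,Y$ that satisfy \eqref{eq:sums} and
\[
  F_n(X+2\nu\,\Id)\ge a,
  \qquad F_n(Y)\le b.
\]
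By \eqref{eq:F-basic},
\[
  F_n(Y)-F_n(X)\le b-a+2n\nu\le\pi-\kappa.
\]
If $3/L\le\sin(\kappa/(2n))$, this contradicts Lemma \ref{lem:gain} with $\gamma=\kappa/2$.
\end{proof}

\section{The Hessian is a measure}\label{sec:measure}

Until the proof of Theorem \ref{thm:BV} at the end of this section, the dimension $n$ is arbitrary.

\begin{definition}\label{def:Cordes}
Let $0<\delta<M$. A function $u\in C(\Ucal)$ satisfies the \emph{borderline Cordes condition} with constants $(\delta,M)$ if
\begin{align*}
  \tr A&\le\sqrt{|A|^2+M^2}-\delta &&\text{for every lower test matrix }A,\\
  -\tr A&\le\sqrt{|A|^2+M^2}-\delta &&\text{for every upper test matrix }A.
\end{align*}
\end{definition}

Since $F_n$ is odd, Lemma \ref{lem:Cordes} shows that \eqref{eq:almost-calibrated} implies this condition with constants $(\kappa/3,\sqrt2)$. It also shows that $F_4(D^2u)=0$ implies the condition with constants $(2/5,5)$.

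For $u\in W^{1,2}_\loc(\Ucal)$, define the distribution
\[
  \mu_u:=M^2+\Delta|Du|^2-\sum_{i,j}\partial_{ij}(\partial_iu\,\partial_ju).
\]
On any open set where $u\in W^{2,2}_\loc$ we have
\begin{equation}\label{eq:null-Lagrangian}
  \mu_u=M^2+|D^2u|^2-(\Delta u)^2=M^2-2\sigma_2(D^2u).
\end{equation}
This is checked by differentiation for smooth $u$, and follows by mollification in general.

\begin{theorem}\label{thm:Cordes}
Let $u$ be locally Lipschitz in $\Ucal$ and satisfy the borderline Cordes condition with constants $(\delta,M)$. Then $D^2u$ and $\mu_u$ are Radon measures, and
\[
  \frac\delta2\,|D^2u|\le\mu_u .
\]
\end{theorem}

\subsection{Approximation by Sobolev functions}
Set
\[
  N(A):=\sqrt{|A|^2+M^2}-\frac\delta2 .
\]
This function is positive and even, and it is $1$-Lipschitz for the Hilbert--Schmidt norm.

\begin{proposition}\label{prop:approximation}
Let $u$ be as in Theorem \ref{thm:Cordes}, and let $B\Subset\Ucal$ be a ball. For every sufficiently small $\eps>0$ there is a function $v_\eps$, belonging to $W^{2,p}(B)$ for all $p<\infty$, such that
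\begin{equation}\label{eq:approximation}
  |v_\eps-u|\le3\eps,
  \qquad
  |\Delta v_\eps|\le N(D^2v_\eps),
  \qquad
  |\Delta v_\eps|\le\frac{C_0}\eps
\end{equation}
almost everywhere in $B$. The constant $C_0$ does not depend on $\eps$.
\end{proposition}

\begin{proof}
Choose a ball $B'$ with $B\Subset B'\Subset\Ucal$, and let $L\ge1$ be a Lipschitz constant for $u$ on $\overline{B'}$. We take $\eps<1$ with $2\eps<\dist(B,\partial B')$, and set
\[
  \Lambda:=\frac{L^2}\eps,
  \qquad
  H:=3\sqrt n\,\Lambda+M,
  \qquad
  N_H:=\min\{N,H\}.
\]
Where $N(A)<H$ we have
\[
  |DN(A)|^2=1-\frac{M^2}{(N(A)+\delta/2)^2}\le1-\frac{M^2}{(H+\delta/2)^2}.
\]
Hence $N_H$ is Lipschitz with a constant $k<1$. Since $|P|\le\tr P$ for $P\ge0$, the functions $\tr A-N(A)$ and $\tr A-N_H(A)$ are nondecreasing in $A$.

Choose $u_0\in C^\infty(\overline B)$ with $|u_0-u|\le\eps$, and let $\chi(s)=\max\{-1,\min\{s/\eps,1\}\}$. We will take for $v_\eps$ a solution $v$ of
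\begin{equation}\label{eq:penalized}
  \Delta v=\chi(v-u_0)\,N_H(D^2v)\quad\text{in }B,
  \qquad v=u_0\quad\text{on }\partial B.
\end{equation}
Any such solution satisfies the last two inequalities in \eqref{eq:approximation}.

\smallskip
\emph{Step 1: existence.}
Let $\Delta^{-1}:L^2(B)\to W^{2,2}(B)\cap W^{1,2}_0(B)$ be the inverse of the Dirichlet Laplacian. Since $B$ is convex, the Miranda--Talenti inequality \cite{Tal65} gives
\[
  \|D^2\Delta^{-1}f\|_{L^2(B)}\le\|f\|_{L^2(B)}.
\]
For each $z\in C(\overline B)$, the map
\[
  f\longmapsto\chi(z)\,N_H\bigl(D^2u_0+D^2\Delta^{-1}f\bigr)
\]
is therefore a contraction of $L^2(B)$ with constant $k$. Its fixed point $f_z$ satisfies
\[
  |f_z|\le H,
  \qquad
  \|f_z-f_{z'}\|_{L^2(B)}\le\frac H{1-k}\,\|\chi(z)-\chi(z')\|_{L^2(B)}.
\]
By interpolation, $z\mapsto f_z$ is continuous from $C(\overline B)$ to $L^p(B)$ for each $p<\infty$, and its range is bounded. By the Calder\'on--Zygmund estimate \cite[Chapter 9]{GT}, the map $z\mapsto\Delta^{-1}f_z$ is a continuous self-map of $C(\overline B)$ with relatively compact range. Schauder's theorem gives a fixed point $z$. The function $v=u_0+z$ lies in $W^{2,p}(B)$ for all $p<\infty$ and solves \eqref{eq:penalized} almost everywhere.

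\smallskip
\emph{Step 2: comparison with $u$.}
Suppose that $v-u>3\eps$ somewhere. Then the function
\[
  v(x)-u(y)-\frac\Lambda2|x-y|^2,
  \qquad (x,y)\in\overline B\times\overline{B'},
\]
attains a maximum larger than $3\eps$ at some point $(x_0,y_0)$. Comparing with its value at $(x_0,x_0)$ gives $|x_0-y_0|\le2L/\Lambda\le2\eps$, so $y_0\in B'$. Since $Ls-\frac\Lambda2s^2\le\frac\eps2$ for all $s$, we also have
\[
  v(x_0)>3\eps+u(y_0)+\frac\Lambda2|x_0-y_0|^2\ge u(x_0)+\frac52\eps>u_0(x_0)+\eps.
\]
Thus $x_0\in B$, and $\Delta v=N_H(D^2v)$ almost everywhere near $x_0$. By Bony's maximum principle \cite{Bon67,Lio83}, a function in $W^{2,p}$ with $p>n$ that solves a continuous degenerate elliptic equation almost everywhere solves it in the viscosity sense. The theorem on sums now gives matrices $X,Y$ satisfying \eqref{eq:sums-quadratic} and
\[
  \tr X\ge N_H(X),
  \qquad
  \tr Y\le N(Y)-\frac\delta2 .
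\]
The second inequality is the hypothesis on $u$. By \eqref{eq:sums-quadratic} we have $N(X)\le|X|+M\le H$, so $N_H(X)=N(X)$. As $X\le Y$, we conclude that
\[
  0\le\tr X-N(X)\le\tr Y-N(Y)\le-\frac\delta2,
\]
which is a contradiction. Hence $v-u\le3\eps$.

The hypothesis on $u$ and the problem \eqref{eq:penalized} are invariant under changing the signs of $u$, $u_0$ and $v$. So $u-v\le3\eps$ as well.
\end{proof}

\subsection{Integration by parts}

\begin{proof}[Proof of Theorem \ref{thm:Cordes}]
The statement is local. Fix a ball $B\Subset\Ucal$, and let $v_\eps$ be given by Proposition \ref{prop:approximation}.

Suppose that $|\tr A|\le N(A)$, and put $S=\sqrt{|A|^2+M^2}$. Since $S\ge\delta$ and $S\ge|A|$,
\[
  (\tr A)^2\le S^2-\delta S+\frac{\delta^2}4\le|A|^2+M^2-\frac\delta2|A|.
\]
We apply this to $A=D^2v_\eps$ and use \eqref{eq:null-Lagrangian}. For every nonnegative $\eta\in C_c^\infty(B)$ we obtain
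\begin{equation}\label{eq:energy}
  \frac\delta2\int\eta\,|D^2v_\eps|
  \le\int M^2\eta+|Dv_\eps|^2\Delta\eta-D^2\eta[Dv_\eps].
\end{equation}
If $B_\eps(x)\subset B$, the interior gradient estimate for Poisson's equation gives
\[
  |Dv_\eps(x)|\le C(n)\Bigl(\eps^{-1}\osc_{B_\eps(x)}v_\eps+\eps\,\|\Delta v_\eps\|_{L^\infty(B)}\Bigr).
\]
By \eqref{eq:approximation} and the Lipschitz continuity of $u$, the right-hand side is bounded independently of $\eps$. So $Dv_\eps$ is locally uniformly bounded, and by \eqref{eq:energy} it is bounded in $W^{1,1}_\loc(B)$. Since $v_\eps\to u$ uniformly, Rellich's theorem shows that $Dv_\eps\to Du$ in $L^1_\loc(B)$, and hence in $L^2_\loc(B)$.

It follows that $Du\in BV_\loc(B)$, and that the right-hand side of \eqref{eq:energy} converges to $\langle\mu_u,\eta\rangle$. By lower semicontinuity of the total variation,
\[
  \frac\delta2\int\eta\,\dd|D^2u|\le\langle\mu_u,\eta\rangle .
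\]
In particular $\mu_u$ is a nonnegative distribution, and so it is a Radon measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
By Lemma \ref{lem:Lipschitz}, $u$ is locally Lipschitz. By Lemma \ref{lem:Cordes}, Theorem \ref{thm:Cordes} applies with $\delta=\kappa/3$ and $M=\sqrt2$. To obtain \eqref{eq:BV-estimate}, test its conclusion with a cutoff function $\eta\in C_c^\infty(B_{2r}(x))$ such that $0\le\eta\le1$, $\eta=1$ on $B_r(x)$, and $|D^2\eta|\le Cr^{-2}$.
\end{proof}

\section{\texorpdfstring{$\eps$}{epsilon}-regularity and the singular set}\label{sec:eps-reg}

\subsection{Small perturbation theorems}
We use the following known results. They concern continuous viscosity solutions, and they require uniform ellipticity only near the Hessian of a reference solution. We state them for the operator $F_n$. Part (i) is due to Savin \cite{Sav07} for constant $f$, and to Fan \cite[Theorem 1.7]{Fan26a} in general. Part (ii) is due to Wang \cite{Wan13}.

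\begin{theorem}\label{thm:Savin}
Let $P$ be a quadratic polynomial with Hessian $A$, and let $\alpha\in(0,1)$. There is $\eps_0=\eps_0(n,\alpha,A)>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u$ is a continuous viscosity solution of $F_n(D^2u)=f$ in $B_1$ and
\[
  \|u-P\|_{L^\infty(B_1)}+\|f-F_n(A)\|_{C^{0,\alpha}(B_1)}\le\eps_0,
\]
then $u\in C^{2,\alpha}(B_{1/2})$.
\item If $u$ is a continuous viscosity solution of $\partial_tu=F_n(D^2u)$ in $B_1\times(-1,0]$ and $|u-P-tF_n(A)|\le\eps_0$ there, then $u$ belongs to the parabolic H\"older class $C^{2,\alpha}$ in $B_{1/2}\times(-1/4,0]$.
\end{enumerate}
\end{theorem}

\subsection{From the Hessian measure to uniform approximation}

\begin{lemma}\label{lem:skeleton}
Let $u\in C(Q_2)$, and suppose that $D^2u$ is a finite measure. Assume that, in the viscosity sense, either $n=3$ and $-\pi/2\le F_3(D^2u)\le\pi/2$, or $n=4$ and $F_4(D^2u)=0$. Let $A\in\Sym(n)$ and $w(x)=u(x)-\frac12A[x]$. Then there is an affine function $\ell$ such that, for every $\rho\in(0,1/2]$,
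\begin{equation}\label{eq:skeleton}
  \|w-\ell\|_{L^\infty(Q_1)}\le C\rho^{2-n}|D^2w|(Q_2)+C(1+\|A\|)\rho^2,
\end{equation}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $m=|D^2w|(Q_2)$. Subtracting an affine function from $u$ does not affect the hypotheses. By the Poincar\'e inequality, we may thus assume that
\[
  \|w\|_{L^1(Q_2)}+\|Dw\|_{L^1(Q_2)}\le Cm,
\]
and prove \eqref{eq:skeleton} with $\ell=0$.

\smallskip
\emph{Step 1: the two-dimensional skeleton.}
Let $J=[-3/2,3/2]$. A smooth function $f$ on $J^2$ satisfies
\[
  \sup_{J^2}|f|\le C\int_{J^2}|f|+|Df|+|\partial_{12}f|,
\]
by the fundamental theorem of calculus in each variable. We apply this to the slices of the mollifications of $w$, which converge uniformly on $J^n$, and integrate in the remaining variables. The result is
\[
  \int_{J^{n-2}}\ \sup_{J^2\times\{z\}}|w|\ \dd z\le Cm.
\]
The same holds for every pair of coordinate directions.

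Consider the cubical grid with vertices $a+\rho\Z^n$, where $a\in[0,\rho)^n$. Its two-dimensional faces lie in planes parallel to the coordinate planes. Sum the suprema of $|w|$ over the intersections of all these planes with $J^n$. By the last inequality, the average of this sum over $a$ is at most $C\rho^{2-n}m$. So we can choose $a$ such that
\begin{equation}\label{eq:two-skeleton}
  |w|\le C\rho^{2-n}m
  \qquad\text{on all two-dimensional faces contained in }J^n.
\end{equation}
Note that every cube of the grid which meets $Q_1$ is contained in $J^n$.

\smallskip
\emph{Step 2: faces of higher dimension.}
Let $K=1+\|A\|$. Let $\Gamma\subset J^n$ be a closed face of dimension at least three, with center $c$ and relative boundary $\partial\Gamma$. We claim that the minimum over $\Gamma$ of
\[
  h(x):=w(x)-K|x-c|^2
\]
is attained on $\partial\Gamma$. Suppose not, and observe that $A+2K\,\Id\ge2\,\Id$.

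If $\Gamma$ has dimension $n$, then $h$ has an interior minimum, so $A+2K\,\Id$ is a lower test matrix for $u$. This is impossible, since $F_n(A+2K\,\Id)\ge3\arctan2>\pi/2$.

Otherwise $n=4$ and, after relabeling the coordinates, $\Gamma\subset\{x_4=c_4\}$. Minimize $h+\Lambda(x_4-c_4)^2$ over the box $\Gamma+[-\frac14,\frac14]e_4$. As $\Lambda\to\infty$, the minimizers accumulate only at minimizers of $h|_\Gamma$, so they are interior points of the box for large $\Lambda$. Hence
\[
  A':=A+2K\,\Id-2\Lambda\,e_4\otimes e_4
\]
is a lower test matrix for $u$. It has three eigenvalues that are at least $2$. Therefore $F_4(A')>3\arctan2-\pi/2>0$, which is again impossible. This proves the claim.

Applying the claim to $(u,A)$ and to $(-u,-A)$, we find that
\[
  \sup_\Gamma|w|\le\sup_{\partial\Gamma}|w|+nK\rho^2 .
\]
We use this on the faces of dimension three and then, if $n=4$, on those of dimension four. Together with \eqref{eq:two-skeleton}, it gives \eqref{eq:skeleton}.
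\end{proof}

\subsection{The elliptic equation}

\begin{proof}[Proof of Theorem \ref{thm:main} and of the first part of Theorem \ref{thm:variable}]
If $n=3$ and $\theta$ is a constant with $|\theta|\ge\pi/2$, then $u$ is analytic everywhere \cite{WaY09,WaY10}. In the remaining cases, either $n=3$ and $\theta\in C^{0,\alpha}_\loc$ takes values in $(-\pi/2,\pi/2)$, or $n=4$ and $\theta=0$. In the first case \eqref{eq:almost-calibrated} holds on every relatively compact open subset of $\Ucal$, with $\kappa$ depending on the subset. In both cases, Lemmas \ref{lem:Cordes} and \ref{lem:Lipschitz} and Theorem \ref{thm:Cordes} show that $Du\in BV_\loc(\Ucal)$.

By the differentiation theorem for Radon measures, for almost every $x_0\in\Ucal$ there is $A\in\Sym(n)$ such that
\[
  |D^2u-A\,\dd x|(Q_r(x_0))=o(r^n)\qquad\text{as }r\downarrow0.
\]
Fix such a point, and set $u_r(x)=r^{-2}u(x_0+rx)$ and $w_r=u_r-\frac12A[x]$. Then $|D^2w_r|(Q_2)\to0$. We apply Lemma \ref{lem:skeleton} to $u_r$, and let first $r$ and then $\rho$ tend to zero. This gives affine functions $\ell_r$ such that
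\[
  u_r-\ell_r\longrightarrow\tfrac12A[x]\qquad\text{uniformly in }Q_1.
\]
The function $u_r-\ell_r$ is a viscosity solution of \eqref{eq:SL} with phase $\theta_r(x)=\theta(x_0+rx)$. By the stability of viscosity solutions under uniform convergence, $F_n(A)=\theta(x_0)$. Consequently
\[
  \|\theta_r-F_n(A)\|_{C^{0,\alpha}(B_1)}=O(r^\alpha).
\]
For small $r$, Theorem \ref{thm:Savin}(i) shows that $u$ is of class $C^{2,\alpha}$ near $x_0$. Hence $|\Sigma_u|=0$.

The same argument applies at every point $x_0\notin\Sigma_u$, with $A=D^2u(x_0)$. So $u\in C^{2,\alpha}_\loc(\Ucal\setminus\Sigma_u)$. When $\theta$ is constant, $u$ is analytic there by the classical regularity theory for analytic elliptic equations.

Finally let $n=3$, so that $M^2=2$. By \eqref{eq:null-Lagrangian} and \eqref{eq:cosine},
\[
  \mu_u=2\cos\theta\,\sqrt{\det\bigl(\Id+(D^2u)^2\bigr)}\,\dd x
  \qquad\text{on the open set }\Ucal\setminus\Sigma_u.
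\]
Since $\mu_u$ is a nonnegative Radon measure on all of $\Ucal$, the volume of the graph of $Du$ over $K\setminus\Sigma_u$ is at most $\mu_u(K)/(2\min_K\cos\theta)$, which is finite.
\end{proof}

\subsection{The flow}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
We first check that every time slice satisfies \eqref{eq:almost-calibrated}. Suppose that $u(\cdot,t_0)-\varphi$ has a strict local minimum at $x_0$, with $\varphi\in C^2$. For large $\Lambda$, the function $u(x,t)-\varphi(x)+\Lambda(t-t_0)^2$ has a local minimum at a point $(x_\Lambda,t_\Lambda)$, and these points tend to $(x_0,t_0)$. The supersolution property and \eqref{eq:time-Lipschitz} give
\[
  F_3(D^2\varphi(x_\Lambda))\le-2\Lambda(t_\Lambda-t_0)\le\frac\pi2-\kappa .
\]
Letting $\Lambda\to\infty$ proves the upper bound in \eqref{eq:almost-calibrated}. The lower bound is symmetric.

The slices have a common modulus of continuity on compact sets. So the bounds of Lemma \ref{lem:Lipschitz} and Theorem \ref{thm:BV} are locally uniform in $t$, and the spatial Hessian $D^2u$ is a Radon measure on $\Ucal\times I$. Also $\partial_tu\in L^\infty$.

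We apply the differentiation theorem with respect to parabolic cubes. For almost every $(x_0,t_0)$ it gives $A\in\Sym(3)$ and $a\in[-\pi/2,\pi/2]$ such that the functions
\[
  w_r(x,t):=r^{-2}u(x_0+rx,t_0+r^2t)-\tfrac12A[x]-at
\]
satisfy
\[
  e_r:=\int_{-1}^1|D^2w_r(\cdot,t)|(Q_2)\,\dd t+\int_{-1}^1\int_{Q_2}|\partial_tw_r|\,\dd x\,\dd t\longrightarrow0
  \qquad\text{as }r\downarrow0.
\]
Let $T_r$ be the set of $t\in(-1,1)$ with $|D^2w_r(\cdot,t)|(Q_2)\le\sqrt{e_r}$. Its complement in $(-1,1)$ has measure at most $\sqrt{e_r}$. By Lemma \ref{lem:skeleton} there are affine functions $\ell_{r,t}$ with
\[
  \sup_{t\in T_r}\|w_r(\cdot,t)-\ell_{r,t}\|_{L^\infty(Q_1)}\longrightarrow0 .
\]
For all $s,t\in(-1,1)$ we have $\|w_r(\cdot,t)-w_r(\cdot,s)\|_{L^1(Q_1)}\le e_r$. Since all norms on affine functions are equivalent, we may take $\ell_{r,t}=\ell_r$ independent of $t$. As $|\partial_tw_r|\le\pi$, it follows that $w_r-\ell_r\to0$ uniformly in $Q_1\times(-1,1)$.

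By stability of viscosity solutions, $a=F_3(A)$. For small $r$ we can therefore apply Theorem \ref{thm:Savin}(ii) to the rescaled solution in the cylinder $B_1\times(-\frac78,\frac18]$. It shows that $u$ is of parabolic class $C^{2,\alpha}$ in a full neighborhood of $(x_0,t_0)$, and hence smooth there by Schauder theory. Thus the open set on which $u$ is smooth has full measure.
\end{proof}

\section{Solutions with large singular sets}\label{sec:examples}

\begin{proof}[Proof of the second part of Theorem \ref{thm:variable}]
Let $d=s-2\in(0,1-\alpha)$, and let $E\subset[0,1]$ be the symmetric self-similar Cantor set of dimension $d$. The $r$-neighborhood of $E$ has measure at most $Cr^{1-d}$ for $r\le1$. Since $\alpha<1-d$, the function $\dist(\cdot,E)^{-\alpha}$ is locally integrable. Let $f\in C^1(\R)$ be a second primitive of this function, and set
\[
  u(x)=f(x_1)-\frac{x_2^2+x_3^2}2,
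  \qquad
  \theta(x)=-\arctan\bigl(\dist(x_1,E)^\alpha\bigr).
\]
Then $\theta\in C^{0,\alpha}(\R^3)$ takes values in $(-\pi/2,0]$. Where $x_1\notin E$, the function $u$ is of class $C^2$ and
\[
  F_3(D^2u)=\arctan\bigl(\dist(x_1,E)^{-\alpha}\bigr)-\frac\pi2=\theta.
\]

Now let $x_1\in E$, so that $\theta(x)=0$. Since $f''(x_1+h)\ge|h|^{-\alpha}$ for almost every $h$, we have
\[
  f(x_1+h)-f(x_1)-f'(x_1)h\ge c\,|h|^{2-\alpha}
\]
with $c>0$. So $u$ has no upper test matrix at $x$, and in particular $x\in\Sigma_u$. If $A$ is a lower test matrix at $x$, its restriction to the $(x_2,x_3)$-plane is at most $-\Id$. Therefore $\lambda_3(A)\le\lambda_2(A)\le-1$, and $F_3(A)<0=\theta(x)$.

Hence $u$ is a viscosity solution of \eqref{eq:SL} in $\R^3$. Its singular set is $E\times\R^2$, which has Hausdorff dimension $s$.
\end{proof}

\begin{remark}
A similar computation shows that $\kappa>0$ is needed in Theorem \ref{thm:BV}. Let $u(x)=f(x_1)$ with $f$ continuous and nowhere differentiable. Every lower test matrix is nonpositive on the $(x_2,x_3)$-plane, so it has $\lambda_2\le0$ and $F_3<\pi/2$. Likewise $F_3>-\pi/2$ on upper test matrices. Thus $u$ satisfies \eqref{eq:almost-calibrated} with $\kappa=0$, but it is not locally Lipschitz and its Hessian is not a measure.
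\end{remark}

\end{document}
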